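\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\wc}{\operatorname{wc}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\nm}[1]{\lVert #1\rVert}
\setlist{itemsep=0.15em,topsep=0.3em}

\title{Tight Bounds for Weighted Flow Time\\ with Uncertain Processing Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study online preemptive scheduling on one machine under the weighted flow time objective, when each job arrives with only a prediction of its processing time. Let $\mu$ be the distortion of the predictions, and let $P,D,W$ be the ratios of processing times, densities and weights. Azar, Leonardi and Touitou (STOC '21) obtained competitive ratios of $O(\mu^3\log(\mu P))$, $O(\mu^3\log(\mu D))$ and $O(\mu^2\log W)$, using algorithms that must be told $\mu$.

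We give a single deterministic algorithm that knows none of these parameters and is
\[
O\bigl(\mu+\min\{\log W,\ \log\log P,\ \log\log D\}\bigr)\text{-competitive},
\]
and we prove a matching lower bound. This determines the deterministic competitive ratio up to a constant factor, for all values of the four parameters. Both bounds are new even for exact processing times, where the best known upper bound was $O(\log\min\{P,D,W\})$.
\end{abstract}

\section{Introduction}

Jobs arrive over time at a single machine, which may preempt a job and resume it later. The \emph{flow time} of a job is the time from its release to its completion, and we wish to minimize the weighted sum of flow times. Guarantees for this problem are stated in terms of the largest ratio $P$ between two processing times, the largest ratio $W$ between two weights, and the largest ratio $D$ between two densities (weight divided by processing time).

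When processing times are known at release, the best known competitive ratio is $O(\log\min\{P,D,W\})$, due to Bansal and Dhamdhere~\cite{BD} and Azar and Touitou~\cite{AT}. The best known deterministic lower bound, due to Bansal and Chan~\cite{BC}, is
\[
\Omega\Bigl(\min\Bigl\{\sqrt{\tfrac{\log W}{\log\log W}},\ \sqrt{\tfrac{\log\log P}{\log\log\log P}}\Bigr\}\Bigr).
\]
The gap is thus roughly quadratic in terms of $W$ and exponential in terms of $P$; see~\cite{Lin} for a recent account.

\paragraph{Predictions and Distortion.}
Azar, Leonardi and Touitou~\cite{ALT21} introduced \emph{scheduling with predicted processing time} (\textsc{sppt}), in which a job reveals only an estimate that is accurate up to a distortion factor $\mu$. For each $\mu$, they gave an algorithm with ratio $O(\mu^3\log(\mu\min\{P,D\}))$ and another with ratio $O(\mu^2\log W)$. They conjectured that the right dependence on $\mu$ is linear, and asked for a \emph{distortion-oblivious} algorithm, meaning one that is not told $\mu$. Both questions have since been settled for unit weights~\cite{ALT22,GKPW}. We know of no improvement to the weighted bounds.

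\subsection{Our Results}

Logarithms are to base $2$. We treat $P,D,W\ge4$ as upper bounds on the three ratios, and write
\[
\Lambda:=\min\{\log W,\ \log\log P,\ \log\log D\}.
\]
We prove the following.
\begin{enumerate}
\item There is a deterministic $O(\mu+\Lambda)$-competitive algorithm for \textsc{sppt} with weighted flow time, which knows none of $\mu,P,D,W$ (Theorem~\ref{thm:upper}).
\item Every deterministic algorithm has competitive ratio $\Omega(\Lambda)$, even when given exact processing times (Theorem~\ref{thm:lower}).
\end{enumerate}
The first result answers both questions of~\cite{ALT21} for weighted flow time, and shows that the cost of distortion is additive. It also improves the dependence on $P$ and $D$ exponentially, even for $\mu=1$. The second shows that the $O(\log W)$ ratio of~\cite{BD} is optimal. Together with a classical lower bound for unit weights, they give the full tradeoff.

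\begin{thm}\label{thm:tight}
For all $\mu\ge1$ and $P,D,W\ge4$, the optimal deterministic competitive ratio on inputs with distortion at most $\mu$ and ratios at most $P,D,W$ is
\[
\Theta\bigl(\min\{\mu,P,D\}+\min\{\log W,\ \log\log P,\ \log\log D\}\bigr).
\]
\end{thm}

\paragraph{Paper Structure.}
Section~\ref{sec:upper} presents the algorithm and its analysis, with supporting proofs in Appendix~\ref{app:upper}. Section~\ref{sec:lower} proves the $\Omega(\Lambda)$ lower bound. Appendix~\ref{app:tight} derives Theorem~\ref{thm:tight}.

\subsection{Our Techniques}

\textbf{The algorithm} places the jobs on a line by predicted density. For each weight class, it cuts the line into \emph{cells}, each holding a controlled amount of lighter jobs. Cells are split much like the nodes of a weight-balanced B-tree~\cite{AV}. A job takes precedence over the lighter jobs up to about the end of its cell; subject to this, denser jobs come first.

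A cell for weight $w$ obeys two limits. Its lighter jobs weigh $O(w)$ within each density scale, a threshold that already appears in~\cite{ALT21}. They also weigh $O(Cw)$ in total, where $C$ is roughly $\Lambda$. Distortion turns out to multiply only the first limit, which is why the ratio is additive. Within a weight class, we limit the number of started jobs by a variant of the rules of Becchetti \emph{et al.}~\cite{BLMP} and of the ZigZag algorithm~\cite{ALT22}.

\textbf{The analysis} matches the remaining work of the algorithm with that of the optimum, and follows the matching over time. This is in the spirit of the borrowing arguments of~\cite{KP,LS}. We show that a job of weight $w$ in the optimum accounts for weight $O(\mu+C)w$ of unstarted jobs in the algorithm. Started jobs are then charged to unstarted jobs and to the contents of cells. A weight class has only $O(\log(\mu P))$ started jobs, so only $O(\log\log(\mu P))$ classes contribute significantly to this charge.

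\textbf{The lower bound} uses the basic move of Bansal and Chan~\cite{BC}, also used in~\cite{Lin}: release jobs at decreasing scales, add a heavy job, and choose when to stop. Our addition is to maintain an offline schedule for \emph{every} prefix of the scales. An interrupted subinstance then keeps most of its value, so each constant gain in the ratio costs only a constant factor in weight.

\subsection{Related Work}

Chekuri, Khanna and Zhu~\cite{CKZ} obtained the earliest polylogarithmic ratio for weighted flow time, $O(\log^2P)$. For randomized algorithms, Lindermayr~\cite{Lin} recently proved a lower bound of $\Omega(\min\{\log\log W,\log\log\log\min\{P,D\}\})$.

For \textsc{sppt} with unit weights, Azar, Leonardi and Touitou~\cite{ALT22} gave a distortion-oblivious $O(\mu\log\mu)$-competitive algorithm and a randomized $\Omega(\mu)$ lower bound. Gupta, Kumar, Panigrahi and Wang~\cite{GKPW} achieved $O(\mu)$, and~\cite{GKLSY} extends this to estimates that arrive while a job is running. The setting with no predictions was studied by Motwani, Phillips and Torng~\cite{MPT}.

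\section{Preliminaries}

\paragraph{The Scheduling Problem.}
An input is a finite set of jobs. Job $q$ has a release time, a weight $w_q>0$ and a processing time $p_q>0$. It is \emph{pending} from its release until its completion. The weighted flow time of a schedule equals the integral over time of its pending weight. Jobs with the same release time are regarded as released one after another.

\paragraph{The \textsc{sppt} Model.}
At the release of $q$, the algorithm learns $w_q$ and a prediction $\tilde p_q>0$. The input has distortion at most $\mu$ if, for some $\theta>0$,
\[
\theta\tilde p_q\le p_q\le\mu\theta\tilde p_q\qquad\text{for every job }q.
\]
This covers both overestimates and underestimates. The algorithm knows neither $\mu$ nor $\theta$.

\paragraph{Notation.}
We write $w(X)$ for the total weight of a set $X$ of jobs. A job is \emph{started} when the algorithm first processes it. A pending job is \emph{partial} if it has been started, and \emph{full} otherwise.

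We fix an optimal schedule $\opt$ that never idles while a job is pending and has finitely many preemptions. (Given any optimal schedule, always run the pending job that it completes first.) The pending weights of the algorithm and of $\opt$ at time $t$ are $U(t)$ and $U^*(t)$.

\section{Weighted Flow Time -- The Upper Bound}\label{sec:upper}

This section proves the following theorem.

\begin{thm}\label{thm:upper}
Algorithm 1 is $O(\mu+\Lambda)$-competitive for \textsc{sppt} with weighted flow time.
\end{thm}

\subsection{The Algorithm}

We round weights up to powers of $2$, at a cost of a factor $2$ in the ratio. Throughout this section and Appendix~\ref{app:upper}, $w_q$ denotes the rounded weight. We fix the constant $A:=1000$.

\begin{defn}[classes, buckets and order]
The \emph{class} of $q$ is $\wc(q):=\log w_q$, and its \emph{bucket} is $b(q):=\lfloor\log(w_q/\tilde p_q)\rfloor$. We write $q\prec q'$ if $b(q)<b(q')$, or if $b(q)=b(q')$ and $q$ was released after $q'$. We then say that $q$ is \emph{left} of $q'$. Intervals of jobs refer to this total order, extended by $\pm\infty$.
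\end{defn}

Buckets determine the true densities up to distortion:
\begin{equation}\label{eq:density}
\frac{2^{b(q)}}{\mu\theta}\le\frac{w_q}{p_q}\le\frac{2^{b(q)+1}}{\theta}.
\end{equation}

\begin{defn}[norm]\label{def:norm}
Consider the jobs released up to and including $q$. Let $k$ be the number of classes they occupy, and let $K$ be the largest number of buckets occupied by those of a single class. Let $C_q$ be the smallest power of $2$ that is at least $\min\{k,\log K+3\}$. For a set $X$ of jobs, define
\[
\nu(X):=\sum_{q\in X}\frac{w_q}{C_q},\qquad
\nm X:=\max\Bigl\{\nu(X),\ \max_\beta w(\{q\in X:b(q)=\beta\})\Bigr\}.
\]
\end{defn}

The values $C_q\ge1$ are nondecreasing in release order; let $C$ be the last one. The norm is monotone and subadditive, and $\nm X\le w(X)\le C\nm X$.

\begin{defn}[walls and cells]
For each integer $l$, the algorithm keeps a finite set of points of the order, called the \emph{level-$l$ walls}. Initially there are none. These walls cut the order into intervals $(u,v]$, called the \emph{level-$l$ cells}. The last cell has $v=\infty$, and all others are \emph{closed}.

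The \emph{load} of a level-$l$ cell is the set of pending jobs in it of class less than $l$. A point is \emph{$l$-admissible} if it is a pending job of class $l-1$ or a level-$(l-1)$ wall.
\end{defn}

\begin{defn}[reach and blocking]
For a pending job $q$ of class $i$, set $R_i(q):=q$. For $j\le i$, let $R_{j-1}(q)$ be the right endpoint of the level-$j$ cell containing $R_j(q)$. A pending job $q'$ of class $j$ is \emph{blocked} if $q'\preceq R_j(q)$ for some pending job $q$ of class greater than $j$.
\end{defn}

We use two immediate properties without further mention. First, $q\preceq R_j(q)\preceq R_{j-1}(q)$. Second, if $R_j(q)\preceq R_j(q')$, then $R_l(q)\preceq R_l(q')$ for all $l\le j$.

\paragraph{Description of the Algorithm.}
The algorithm normally runs the rightmost unblocked job. Such a job exists, since the heaviest pending class is never blocked. The only exception is that it may continue a nearby partial job of the same class, rather than start a new job. The exception is governed by \emph{marks}; a marked job stays marked until it completes.

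\begin{center}
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm 1}

\smallskip
\textbf{Upon a release:} call \textsc{Repair}.

\smallskip
\textbf{Upon the completion of $x$:} at every level greater than $\wc(x)$, delete all walls $\succeq x$. Then call \textsc{Repair}.

\smallskip
\textsc{Repair}:
\begin{enumerate}
\item For each level $l$ in increasing order, while some level-$l$ cell has a load of norm greater than $5A2^l$, split it. The new wall is the leftmost $l$-admissible point $u$ in the cell such that the part of the load that is $\preceq u$ has norm at least $A2^l$.
\item For each class $j$ with a pending job, let $a$ be its rightmost pending job and $m$ its rightmost marked job. Mark $a$ if $m$ does not exist, or if more than two pending class-$j$ jobs are right of $m$, or if $[m,a)$ contains a wall of level $j$ or $j+1$.
\end{enumerate}

\textsc{Process}: let the \emph{leader} $a$ be the rightmost unblocked pending job. Let the \emph{base} $m$ be the rightmost marked job of class $\wc(a)$. If $a$ is full and $(m,a)$ contains a partial job of class $\wc(a)$, process that job. Otherwise, process $a$.
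\end{minipage}}
\end{center}

Only finitely many levels need attention in \textsc{Repair}. Low levels have empty loads, and at high levels the threshold exceeds the total pending weight. The processed job changes only at releases and completions.

\subsection{Analysis}

Call a release, completion or preemption in either schedule an \emph{event}. Fix a time $t$ at which no event occurs, and write $U=U(t)$ and $U^*=U^*(t)$. We prove local competitiveness.

\begin{lem}\label{lem:local}
$U\le O(\mu+C)\cdot U^*$.
\end{lem}

Cut $[0,t]$ at all events, and call the pieces in which the machine is busy \emph{steps}. Within a step, the pending jobs, walls, marks, leader and base are fixed. The \emph{class of a step} is the class of its leader. The next two propositions are proved in Appendix~\ref{app:structure}.

\begin{prop}\label{prop:step}
Consider a step of class $i$ with leader $a$, base $m$ and processed job $x$. Then $m\preceq x\preceq a$, and the following hold.
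\begin{enumerate}[label=(\alph*)]
\item The leader is the rightmost pending job of class $i$, and at most two pending jobs of class $i$ are right of $m$. If $x$ is marked, then $x=a$.
\item $R_j(m)=R_j(x)=R_j(a)$ for all $j<i$.
\item $R_i(q)\prec m$ for every pending $q$ of class greater than $i$.
\item $R_j(q)\preceq R_j(m)$ for every $j<i$ and every pending $q$ of class at least $j$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:inv}
Part 1 of \textsc{Repair} is well defined and terminates. After it:
\begin{enumerate}[label=(I\arabic*)]
\item the load of every level-$l$ cell has norm at most $5A2^l$, and at least $A2^l$ if the cell is closed;
\item every level-$l$ wall is $l$-admissible.
\end{enumerate}
Moreover, $R_j(q)$ never moves right while $q$ is pending.
\end{prop}

\begin{defn}[low jobs and steps]
Let $j$ be a class and $d$ a job, not necessarily pending. A pending job $q$ is \emph{$(j,d)$-low} if $R_{\min\{j,\wc(q)\}}(q)\preceq d$. A step is $(j,d)$-low if its base is.
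\end{defn}

A $(j,d)$-low job is $\preceq d$, and it stays low until it completes. A step that processes a low job is low, since the base has the same class and is not to its right.

\begin{prop}\label{prop:low}
In a $(j,d)$-low step, let $B$ be the set of pending jobs that are not $(j,d)$-low. Then $\nm B\le11A2^j$, and all jobs of $B$ have class at most $j$. If $B$ contains a job of class $j$, then the step has class $j$.
\end{prop}

\begin{proof}
Let the step have class $i$ and base $m$. Put $h=\min\{i,j\}$, so that $R_h(m)\preceq d$. If $h<i$, all pending jobs of class at least $h$ are low, by Proposition~\ref{prop:step}(d). If $h=i$, all those of class greater than $h$ are low by (c), and all but two of class $h$ are low by (a). This proves the claims about classes.

A job $q\in B$ of class $l<h$ satisfies $R_h(m)\prec q\preceq R_l(m)$, by (d). Hence $R_g(m)\prec q\preceq R_{g-1}(m)$ for some $g$ with $l<g\le h$. So $q$ is in the load of the level-$g$ cell containing $R_g(m)$. By (I1),
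\[
\nm B\le2\cdot2^h+\sum_{g\le h}5A2^g\le11A2^j.\qedhere
\]
\end{proof}

\subsubsection{Bounding the Full Jobs}

The next proposition, proved in Appendix~\ref{app:tokens}, matches the remaining work of the two schedules. It is our only link to $\opt$.

\begin{prop}\label{prop:tokens}
There is a finite set of \emph{tokens} with the following properties. Each token has a positive \emph{mass} and an \emph{owner}, which is a job pending in $\opt$ at $t$. From the owner's release until $t$, the token has a \emph{host}, which is a job pending in the algorithm.
\begin{enumerate}[label=(T\arabic*)]
\item The tokens owned by $o$ have total mass at most $p_o$, and their first host is $o$.
\item The tokens hosted by $q$ always have total mass at most $p_q$. At time $t$, their total mass is the remaining processing time of $q$ in the algorithm.
\item A token changes its host, or \emph{moves}, only at the end of a step in which its host is processed. The new host is pending in that step.
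\end{enumerate}
\end{prop}

The \emph{value} of a token is its mass times $w_q/p_q$, where $q$ is its host at $t$. By (T2), the tokens on $q$ at $t$ have total value at most $w_q$, with equality if $q$ is full.

\begin{lem}\label{lem:full}
The tokens owned by a job $o$ have total value $O(\mu+C)\cdot w_o$. Consequently, the total weight $F$ of the full jobs at $t$ is $O(\mu+C)\cdot U^*$.
\end{lem}

\begin{proof}
If no token of $o$ ever moves, their value is at most $w_o$. Otherwise we account for them in \emph{stages}. A stage has a set $T$ of tokens and a \emph{pivot} job $d$, which some token of $T$ leaves. Its class is $j:=\wc(d)$. The first stage has all tokens of $o$, and $d=o$.

In each stage, we will choose a step $s$ in which a token of $T$ moves, and a set $B$ of jobs pending in $s$, such that:
\begin{enumerate}[label=(S\arabic*)]
\item $\nm B\le11A2^j$, all jobs of $B$ have class at most $j$, and every other job pending in $s$ is $\preceq d$;
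\item every token of $T$ that moves in a step later than $s$ is hosted by a job of $B$ at the end of $s$.
\end{enumerate}
Let $T'$ be the set of tokens in (S2). If $T'$ is empty, we stop. Otherwise the next stage has the tokens $T'$, and its pivot $d'$ is their leftmost host at the end of $s$.

A stage is a \emph{repeat} if it has the same class as the preceding stage, and is \emph{ordinary} otherwise. We will show that in a repeat, $B$ contains only classes less than $j$. Thus a repeat always follows an ordinary stage, and each class has at most two stages.

\medskip
\textbf{Ordinary stages.} Let $s$ be the last $(j,d)$-low step in which a token of $T$ moves. It exists, because a step that processes $d$ is low. Let $B$ consist of the jobs pending in $s$ that are not low. Proposition~\ref{prop:low} gives (S1). A low host stays low, so a token that leaves it does so in a low step. This gives (S2), by the choice of $s$.

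\medskip
\textbf{Repeats.} Let $d_0$ and $s_0$ be the pivot and step of the preceding, ordinary stage. We know two facts.
\begin{enumerate}[label=(F\arabic*)]
\item No step after $s_0$ in which a token of $T$ moves is $(j,d_0)$-low.
\item In $s_0$, no marked job of class $j$ is right of $d_0$.
\end{enumerate}
The first holds by the choice of $s_0$. For the second, note that $d$ has class $j$ and is not $(j,d_0)$-low in $s_0$. By Proposition~\ref{prop:low}, $s_0$ has class $j$. Its base is therefore the rightmost marked job of class $j$, and is $\preceq d_0$.

Call a pending job $q$ \emph{safe} if at least one of the following holds:
\begin{itemize}
\item[($\alpha$)] $q$ is $(j-1,d)$-low;
\item[($\beta$)] $\wc(q)\ge j$, $R_j(q)\preceq d$, and no marked job of class $j$ lies in $(d_0,R_j(q))$.
\end{itemize}
Safe jobs are $\preceq d$. We claim that they stay safe. Reaches never move right, so ($\alpha$) persists, and ($\beta$) can fail only when a class-$j$ job left of $R_j(q)$ is marked. That job is then the rightmost of its class, so $R_j(q)$ is not a pending class-$j$ job. Hence $\wc(q)>j$, and $R_j(q)$ is a level-$(j+1)$ wall. By (I2), it is also a level-$j$ wall. Thus $R_{j-1}(q)=R_j(q)\preceq d$, and ($\alpha$) holds.

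By (F2), $d$ is safe in $s_0$, and a token of $T$ leaves $d$ in a later step. Let $s$ be the last step in which a token of $T$ leaves a safe job; it comes after $s_0$. Let $B$ consist of the jobs pending in $s$ that are not safe. Then (S2) holds as before.

It remains to bound the norm and the classes of $B$. Let $x$ be the safe job processed in $s$, and let $m$ be the base. If $x$ satisfies ($\alpha$), then $s$ is $(j-1,d)$-low, and Proposition~\ref{prop:low} gives both bounds.

Suppose that $x$ satisfies ($\beta$). We claim that $R_j(q)\preceq R_j(x)$ for every pending $q$ of class at least $j$. If $\wc(x)>j$, this is Proposition~\ref{prop:step}(b),(d). If $\wc(x)=j$, then $d_0\prec m\preceq x$ by (F1), so $m=x$ by ($\beta$). Then $x$ is the leader, and the claim follows from Proposition~\ref{prop:step}(a),(c).

Hence all pending jobs of class at least $j$ satisfy ($\beta$), and $B$ consists of lighter jobs that are right of $d$. As $s$ is $(j,d)$-low, Proposition~\ref{prop:low} gives $\nm B\le11A2^j$.

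\medskip
\textbf{Summing the values.} Give the first stage the budget $M=w_o$. Give each later stage the budget $M=\nm B$, where $B$ is the set of the preceding stage. In every stage,
\begin{equation}\label{eq:mass}
\operatorname{mass}(T)\le2\mu\theta M\,2^{-b(d)}.
\end{equation}
For the first stage, this follows from (T1) and~\eqref{eq:density}. For later stages, each bucket holds weight at most $\nm B$ of $B$, so (S2), (T2) and~\eqref{eq:density} give
\[
\operatorname{mass}(T')\le\sum_{q\in B,\ q\succeq d'}p_q
\le\mu\theta\sum_{\beta\ge b(d')}\nm B\,2^{-\beta}
=2\mu\theta\nm B\,2^{-b(d')}.
\]

The tokens of $T\setminus T'$ have their final hosts at the end of $s$. Those hosted in $B$ have total value at most $w(B)\le C\nm B$. The others have hosts $\preceq d$, so their total value is at most $4\mu M$, by~\eqref{eq:density} and~\eqref{eq:mass}.

There are at most two stages for each class $j\le\wc(o)$, so the norms $\nm B$ sum to at most $44Aw_o$. The total value is therefore at most $4\mu w_o+(4\mu+C)\cdot44Aw_o$.
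\end{proof}

\subsubsection{Bounding the Partial Jobs}

We first bound the weight of a single job.

\begin{prop}\label{prop:heavy}
Every job pending in the algorithm at $t$ has weight at most $U^*+U/A$.
\end{prop}

\begin{proof}
Let the job have class $h$, and take a token that it hosts at $t$. If the owner has class at least $h$, then $2^h\le U^*$.

Otherwise, we claim that $R_{h-1}(q)\ne\infty$ whenever the token has a host $q$ of class at least $h$. Since reaches never move right, it suffices to check a move to $q$ from a job $x$. If $\wc(x)<h$, the claim follows from Proposition~\ref{prop:step}(c). If $\wc(x)\ge h$, then $R_{h-1}(q)\preceq R_{h-1}(x)\ne\infty$, by (b), (d) and induction. So a level-$h$ wall exists at $t$, and (I1) gives $U\ge A2^h$.
\end{proof}

The following properties of marks are proved in Appendix~\ref{app:structure}.

\begin{prop}\label{prop:marks}
The following hold for pending jobs $z\prec z'$ of class $j$.
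\begin{enumerate}[label=(\alph*)]
\item While a class-$j$ job is marked or partial, no job of class at most $j$ to its left is processed.
\item If $z,z'$ are both partial, then $z'$ was released after $z$ was started, and $b(z)<b(z')$.
\item If $z,z'$ are both partial, then $[z,z']$ contains a marked job of class $j$.
\item If $z,z'$ are both marked, then $(z,z')$ contains a full job of class $j$, or $[z,z')$ contains a wall of level $j$ or $j+1$.
\end{enumerate}
\end{prop}

For each class, list its partial jobs at $t$ from left to right. Cut the list into \emph{blocks} of $52$ consecutive jobs, leaving fewer than $52$ over.

\begin{prop}\label{prop:block}
Let $z$ and $z'$ be the first and last jobs of a block of class $j$. At time $t$, at least one of the following holds.
\begin{enumerate}
\item The interval $(z,z')$ contains a full job of class $j$.
\item Some bucket in $[b(z),b(z')]$ has pending weight at least $A2^j$.
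\item The set $Y$ of pending jobs released after $z$ was started and before $z'$ was started has $\nu(Y)\ge A2^j$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that the first two fail. Consider a moment inside the step that starts $z'$. By Proposition~\ref{prop:marks}(b), the whole block is then partial. By (a), the jobs of class at most $j$ that are then pending left of $z'$ receive no further processing up to $t$.

Apply (c) to the $26$ disjoint pairs of consecutive jobs in the block. This gives $26$ marked class-$j$ jobs in $[z,z']$ at that moment. No full class-$j$ job lies between them, so (d) gives $25$ distinct walls in $[z,z')$, each of level $j$ or $j+1$. At least $13$ have the same level, so $(z,z')$ contains $12$ closed cells of that level.

The loads of these cells consist of jobs of class at most $j$, which are still pending at $t$. Each load has norm at least $A2^j$. Since the second alternative fails, each has $\nu$-value at least $A2^j$.

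The step that started $z$ was $(j,z)$-low. By Proposition~\ref{prop:low}, the jobs then pending right of $z$ have $\nu$-value at most $11A2^j$. All other jobs in the $12$ loads belong to $Y$, so $\nu(Y)\ge A2^j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Give a block of class $j$ the \emph{charge} $2^j$. We bound the total charge under each alternative of Proposition~\ref{prop:block}. By Proposition~\ref{prop:marks}(b), the blocks of one class have disjoint bucket ranges and disjoint sets $Y$.

\textbf{Alternative 1.} These blocks have total charge at most $F$.

\textbf{Alternative 2.} A bucket of pending weight $M$ serves at most one block of each class $j$, and only if $2^j\le M/A$. The total charge is at most $2U/A$.

\textbf{Alternative 3.} The \emph{phase} of a step is the value $C_q$ of the most recently released job $q$. Let $\gamma\le\gamma'$ be the phases in which $z$ and $z'$ were started. Every $q\in Y$ has $\gamma\le C_q\le\gamma'$, so $w(Y)\ge\gamma A2^j$.

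For each $\gamma$, each class has at most one block with $\gamma'>\gamma$, and its charge is $2^j\le U/(A\gamma)$. Summing over $j$ and over the powers of two $\gamma\ge1$ gives at most $4U/A$.

Now fix $\gamma$, and let $n_j$ count the class-$j$ blocks with $\gamma'=\gamma$. Let $U_\gamma$ be the pending weight of the jobs with $C_q=\gamma$, and put $u=U_\gamma/(A\gamma)$. Since the sets $Y$ are disjoint, $n_j2^j\le u$.

Let $k,K$ be the counters of Definition~\ref{def:norm} at the last release with $C_q=\gamma$. All jobs of these blocks were released by then. So $n_j>0$ for at most $k$ classes, and $\sum_jn_j2^j\le ku$. Also $n_j\le K$, because the bucket ranges are disjoint. Hence the classes with $2^j\le u/K$ contribute at most $2u$ in total. At most $\log K+1$ other classes have $n_j>0$, as this requires $2^j\le u$. Therefore
\[
\sum_jn_j2^j\le\min\{k,\log K+3\}\cdot u\le\gamma u=U_\gamma/A.
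\]
Summing over $\gamma$ gives at most $U/A$.

\medskip
Altogether, the blocks have charge at most $F+7U/A$. By Proposition~\ref{prop:heavy} and a geometric sum, the partial jobs outside blocks weigh at most $104(U^*+U/A)$. Thus
\[
U\le F+52\Bigl(F+\frac{7U}{A}\Bigr)+104\Bigl(U^*+\frac UA\Bigr)=53F+104U^*+\frac{468}{A}\,U.
\]
As $A=1000$, we get $U\le106F+208U^*$. Lemma~\ref{lem:full} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Integrating Lemma~\ref{lem:local} over time gives the ratio $O(\mu+C)$. There are at most $\log W+2$ classes. Within a class, processing times differ by a factor of at most $\min\{P,2D\}$, so the class occupies at most $\log(\mu\min\{P,2D\})+2$ buckets. Hence $C=O(\mu+\Lambda)$.
\end{proof}

\section{Weighted Flow Time -- The Lower Bound}\label{sec:lower}

In this section, processing times are revealed exactly at release.

\begin{thm}\label{thm:lower}
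For every integer $c\ge1$, every deterministic algorithm has competitive ratio at least $c/3$ on inputs with $W\le6^c$ and $P,D\le2^{2^{O(c)}}$.
\end{thm}

\subsection{The Adversary}

Fix a deterministic algorithm, which may idle. Put
\[
L=6^c,\qquad N=18^c,\qquad \delta_i=(8N)^{-i}\quad(i\ge0).
\]
Let $V$ be the total remaining processing time in a non-idling schedule. It is the same for all such schedules.

Between operations, the adversary is at some \emph{height} $h\ge0$, and $V=1-\delta_h$. It keeps \emph{positions} $1,\dots,h$, each of which is empty or holds a job. It starts at height $0$ and has two operations.

\paragraph{\textsc{Push}.}
Release a job of weight $1$ and processing time $\delta_h-\delta_{h+1}$, and put it in position $h+1$. The height becomes $h+1$, and no time passes.

\paragraph{\textsc{Replace}$(j)$, for $0\le j<h$.}
Release a job $J$ of weight $h+1-j$ and processing time $\delta_j$. If nothing else is released, then for $j<i\le h+1$ the volume $V$ reaches $1-\delta_i$ after time
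\[
\tau_i=\delta_j+\delta_i-\delta_h.
\]
Let $e_i$ be the remaining processing time of $J$ in the algorithm at that moment. The adversary can compute it by simulation.

Choose the smallest $i\in\{j+1,\dots,h+1\}$ with $e_i\ge\delta_{i-1}/2$. It exists, because $e_{h+1}\ge\delta_j-\tau_{h+1}\ge\delta_h/2$. Wait for time $\tau_i$, so that the height becomes $i$. Discard the positions above $i$, and make $J$ the job in position $i$. If $i-1>j$, also empty position $i-1$.

\medskip
The adversary combines these operations recursively.
\begin{itemize}
\item \textsc{Fill}$(0,n)$ performs $n$ \textsc{Push} operations.
\item For $k\ge1$, \textsc{Fill}$(k,n)$ performs \textsc{Round}$(k)$ exactly $\lfloor n/6^k\rfloor$ times, and then \textsc{Fill}$(k-1,n\bmod6^k)$.
\item \textsc{Round}$(k)$, begun at height $j$, performs \textsc{Fill}$(k-1,6^k-1)$ and then \textsc{Replace}$(j)$, reaching some height $i$. It ends with \textsc{Fill}$(k-1,j+6^k-i)$.
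\end{itemize}
By induction, \textsc{Fill}$(k,n)$ raises the height by exactly $n$, and \textsc{Round}$(k)$ raises it by exactly $6^k$. Neither exceeds its final height or changes a position that existed when it began. The job released by the \textsc{Replace} operation of \textsc{Round}$(k)$ has weight $6^k$.

\subsection{Analysis}

\begin{lem}\label{lem:positions}
After any sequence of operations with at most $N$ \textsc{Replace} operations, ending at height $h$:
\begin{enumerate}[label=(\alph*)]
\item a job in position $l$ has remaining processing time at least $\delta_{l-1}/4$ in the algorithm;
\item some schedule has pending weight at most $h$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A job enters position $l$ with remaining time at least $\delta_{l-1}/2$. Consider a later \textsc{Replace}$(j)$ that leaves it in place. If $l\le j$, the operation lasts $\tau_i\le2\delta_j\le2\delta_l$. Otherwise $j<l\le i-2$. Since $\tau_i\le\tau_{i-1}$ and $i$ is minimal, the time not spent on $J$ is at most
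\[
\tau_{i-1}-(\delta_j-e_{i-1})<\delta_{i-1}+\delta_{i-2}/2\le\delta_l.
\]
In total, the job thus receives at most $2N\delta_l=\delta_{l-1}/4$ further processing.

(b) For a set $S$ of released jobs, consider a non-idling schedule that runs jobs of $S$ only when nothing else is pending. Let $V_S$ be the remaining processing time of $S$ in it. Then $V_S$ decreases only while $V_S=V$. Also, adding a just-released job $q$ to $S$ increases $V_S$ by $p_q$.

We maintain sets $S_0=\emptyset,S_1,\dots,S_h$ with
\[
w(S_l)\le l\qquad\text{and}\qquad V_{S_l}\ge1-\delta_l.
\]
The second inequality persists as long as $V\ge1-\delta_l$, so an operation preserves it for every $l$ up to the new height. A new set is needed only when the height rises to $h+1$.

After \textsc{Push}, let $S_{h+1}$ consist of $S_h$ and the new job. After \textsc{Replace}$(j)$ with $i=h+1$, let $S_{h+1}=S_j\cup\{J\}$. Its weight is at most $h+1$, and at the release of $J$ we have $V_{S_{h+1}}\ge(1-\delta_j)+\delta_j=1$. Both inequalities therefore hold at the end of the operation.

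Finally, $V_{S_h}\ge1-\delta_h=V$. So only jobs of $S_h$ are pending in the schedule for $S_h$.
\end{proof}

\begin{lem}\label{lem:fill}
\textsc{Fill}$(k,n)$ uses at most $3^kn$ \textsc{Replace} operations. When it ends, for every $n'\le n$, its first $n'$ positions hold weight at least $\frac k2n'-6^k$. For $k\ge1$, the $6^k$ positions of a \textsc{Round}$(k)$ hold weight at least $\frac k26^k$.
\end{lem}

\begin{proof}
We use induction on $k$; the case $k=0$ is immediate. A round uses at most $2\cdot3^{k-1}6^k+1\le3^k6^k$ \textsc{Replace} operations, which gives the count.

Take the first $n'\le6^k$ positions of a finished round, and ignore positions $i-1$ and $i$. What remains is a prefix of the first \textsc{Fill} and a prefix of the second, either of which may be empty. Their total length is at least $n'-2$. Using $k-1\le6^{k-1}$, their weight is at least
\[
\frac{k-1}2(n'-2)-2\cdot6^{k-1}\ \ge\ \frac{k-1}2n'-\frac{6^k}2\ \ge\ \frac k2n'-6^k.
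\]
For $n'=6^k$, position $i$ adds another $6^k$, which proves the claim about rounds.

A prefix of length $n'<6^k$ of the trailing \textsc{Fill}$(k-1,\cdot)$ also has weight at least $\frac k2n'-6^k$. Every prefix of \textsc{Fill}$(k,n)$ consists of whole rounds followed by one prefix of these two kinds, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Perform \textsc{Round}$(c)$ from height $0$. This uses at most $N$ \textsc{Replace} operations. By the two lemmas, the algorithm now has jobs of total weight at least $cL/2$, each with remaining time at least $\delta_L$. Some other schedule has pending weight at most $L$.

We finish with the standard stream of short jobs. Put $\varepsilon=\delta_L/(cL)$. Starting now, release a job of weight $1$ and processing time $\varepsilon$ every $\varepsilon$ time units.

As long as the algorithm has spent less than $\delta_L$ further time on old jobs, their pending weight is at least $cL/2$. Once it has spent that much, at least $\delta_L/\varepsilon=cL$ stream jobs are pending for as long as the stream lasts. The other schedule serves each stream job at once, and has pending weight at most $L+1$.

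The cost of that schedule before and after the stream does not depend on the stream's length. Since $cL/(2L+2)>c/3$, a long enough stream gives ratio at least $c/3$.

All weights lie in $[1,L]$ and all processing times in $[\varepsilon,1]$. Hence $W\le6^c$ and $P,D\le cL^2(8N)^L=2^{2^{O(c)}}$.
\end{proof}

\section{Discussion and Open Problems}

Theorem~\ref{thm:tight} settles the deterministic ratio in terms of $\mu,P,D,W$, up to a constant factor that we have not tried to optimize. In particular, predictions with distortion $O(\Lambda)$ are asymptotically as good as exact processing times. This includes the semiclairvoyant model of~\cite{BLMP}.

The randomized ratio remains open. Our adversary simulates the algorithm, so Theorem~\ref{thm:lower} does not apply to randomized algorithms, and the lower bound of~\cite{Lin} is logarithmic in $\Lambda$. It would also be interesting to extend Theorem~\ref{thm:upper} to estimates that arrive only during processing, as in~\cite{GKLSY}.

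\begin{thebibliography}{99}\small
\bibitem{AV} L.~Arge and J.~S. Vitter. Optimal external memory interval management. \emph{SIAM J. Comput.}, 32(6), 2003.
\bibitem{ALT21} Y.~Azar, S.~Leonardi, and N.~Touitou. Flow time scheduling with uncertain processing time. In \emph{STOC}, 2021. arXiv:2103.05604.
\bibitem{ALT22} Y.~Azar, S.~Leonardi, and N.~Touitou. Distortion-oblivious algorithms for minimizing flow time. In \emph{SODA}, 2022. arXiv:2109.08424.
\bibitem{AT} Y.~Azar and N.~Touitou. Improved online algorithm for weighted flow time. In \emph{FOCS}, 2018.
\bibitem{BC} N.~Bansal and H.-L. Chan. Weighted flow time does not admit $O(1)$-competitive algorithms. In \emph{SODA}, 2009.
\bibitem{BD} N.~Bansal and K.~Dhamdhere. Minimizing weighted flow time. \emph{ACM Trans. Algorithms}, 3(4), 2007.
\bibitem{BLMP} L.~Becchetti, S.~Leonardi, A.~Marchetti-Spaccamela, and K.~Pruhs. Semi-clairvoyant scheduling. \emph{Theor. Comput. Sci.}, 324(2--3), 2004.
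\bibitem{CKZ} C.~Chekuri, S.~Khanna, and A.~Zhu. Algorithms for minimizing weighted flow time. In \emph{STOC}, 2001.
\bibitem{GKLSY} A.~Gupta, H.~Kaplan, A.~Lindermayr, J.~Schl\"oter, and S.~Yingchareonthawornchai. Better late than never: Online flow time scheduling with online estimates. arXiv:2609.07402, 2026.
\bibitem{GKPW} A.~Gupta, A.~Kumar, D.~Panigrahi, and Z.~Wang. An optimal online algorithm for robust flow time scheduling. In \emph{SODA}, 2026.
\bibitem{KP} B.~Kalyanasundaram and K.~Pruhs. Speed is as powerful as clairvoyance. \emph{J. ACM}, 47(4), 2000.
\bibitem{Lin} A.~Lindermayr. Weighted flow time does not admit constant-competitive randomized algorithms. arXiv:2611.30319, 2026.
\bibitem{LS} A.~Lindermayr and J.~Schl\"oter. Delayed-clairvoyant flow time scheduling via a borrow graph analysis. arXiv:2602.21827, 2026.
\bibitem{MPT} R.~Motwani, S.~Phillips, and E.~Torng. Nonclairvoyant scheduling. \emph{Theor. Comput. Sci.}, 130(1), 1994.
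\end{thebibliography}

\appendix

\section{Additional Proofs from Section~\ref{sec:upper}}\label{app:upper}

\subsection{Walls and Marks}\label{app:structure}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
If a job is unblocked, so is every pending job of its class to its right. Hence $a$ is the rightmost pending job of class $i$. By part 2 of \textsc{Repair}, the base $m$ exists, at most two pending class-$i$ jobs are right of it, and $[m,a)$ contains no wall of level $i$ or $i+1$. If $x\ne a$, then $x\in(m,a)$, so $x$ is unmarked. This proves (a).

The jobs $m,x,a$ lie in one level-$i$ cell, which proves (b). If $\wc(q)>i$, then $R_i(q)\prec a$, because $a$ is unblocked. As $R_i(q)$ is a level-$(i+1)$ wall, it is not in $[m,a)$. This proves (c).

For (d), a job $q$ of class at least $i$ has $R_i(q)\preceq a$, by (a) and (c). So $R_j(q)\preceq R_j(a)=R_j(m)$. For a job $q$ of class $l<i$, it suffices to show that $q\preceq R_l(m)$. We do so by downward induction on $l$. If $q$ is unblocked, then $q\preceq a\preceq R_l(a)=R_l(m)$. Otherwise, $q\preceq R_l(q')\preceq R_l(m)$ for some heavier pending job $q'$.
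\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inv}]
We use induction over releases and completions. A release preserves (I2) and the lower bound in (I1).

Consider the completion of a job $x$ of class $i$. Walls and loads at levels up to $i$ are unchanged. At higher levels, the surviving walls are exactly those left of $x$. They remain admissible, and the closed cells they bound keep their loads. So (I2) and the lower bound in (I1) hold whenever \textsc{Repair} is called.

Now consider a level-$l$ cell whose load has norm greater than $5A2^l$, after level $l-1$ has been repaired. Cut it into pieces at all its $l$-admissible points. Each piece lies in one level-$(l-1)$ cell and contains at most one pending job of class $l-1$. Its share of the load therefore has norm at most
\[
(5A+1)2^{l-1}\le3A2^l.
\]
The shortest prefix of pieces with norm at least $A2^l$ thus has norm less than $4A2^l$. By subadditivity, the remaining pieces have norm greater than $A2^l$. So the point $u$ exists and is interior to the cell, and the split preserves (I2) and the lower bound in (I1). Both new loads are proper subsets of the old one, so the splitting terminates. It then leaves the upper bound in (I1) satisfied.

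Adding a wall cannot move a reach to the right. It remains to consider the deletions at the completion of $x$. The reaches of jobs of class at most $i$ use only levels up to $i$, which are unchanged. Let $q$ be heavier. The walls of level greater than $i$ that define its reaches are the points $R_l(q)$ with $i\le l<\wc(q)$. By Proposition~\ref{prop:step}(c), applied to the step just ended, they are all left of $x$. They survive, so the reaches of $q$ are unchanged.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:marks}]
(a) Let $q$ be a marked or partial job of class $j$, and suppose that a job $x\prec q$ of class at most $j$ is processed. Proposition~\ref{prop:step}(c) rules out $\wc(x)<j$. So $\wc(x)=j$, and $x$ is not the leader $a$. Then $x$ and $a$ are the only pending class-$j$ jobs right of the base, so $q=a$. But in this case $a$ is full and unmarked, a contradiction.

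(b) A job is started only as the leader, and is then the rightmost pending job of its class. So $z'$ was released after $z$ was started. Within a bucket, later jobs lie further left, so $z\prec z'$ forces $b(z)<b(z')$.

(c) When $z'$ was started, it was a full leader and $z$ was already partial. As $z'$ was processed, $z$ was not strictly between the base $m$ and $z'$. So $m\in[z,z']$. By (a), $m$ is still pending.

(d) We may assume that no marked class-$j$ job lies between $z$ and $z'$. A job is marked only when it is the rightmost of its class, so $z$ was marked first. Just before $z'$ was marked, $z$ was the rightmost marked job of the class, since by (a) any marked job between them would still be pending.

At that moment, therefore, either $[z,z')$ contained a wall of level $j$ or $j+1$, or $(z,z')$ contained two pending class-$j$ jobs. In the second case, one of the two was full by (c), and it is still full by (a). In the first case, deleting the wall requires completing a job of class at most $j$ left of $z'$, which (a) forbids.
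\end{proof}

\subsection{Tokens}\label{app:tokens}

\begin{proof}[Proof of Proposition~\ref{prop:tokens}]
Neither schedule idles while it has a pending job, so they are busy at the same times. We build the tokens forward in time. A token may be split into parts, which inherit its owner and its history of hosts.

Between steps, we maintain two equalities. The mass hosted by each job equals its remaining processing time in the algorithm. The mass owned by each job equals its remaining processing time in $\opt$.

At the release of $q$, create a token of mass $p_q$ with owner and host $q$. Now consider a step of length $\varepsilon$ in which the algorithm processes $x$ and $\opt$ processes $o$. After splitting tokens, choose a set $H$ hosted by $x$ and a set $G$ owned by $o$, each of mass $\varepsilon$.

The sets $H\setminus G$ and $G\setminus H$ have equal mass. After finitely many further splits, we can pair their tokens by equal masses. Move each token of $H\setminus G$ to the host of its partner, and delete $G$. The mass hosted by $x$ and the mass owned by $o$ each fall by $\varepsilon$, and all other totals are unchanged.

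The tokens that survive until $t$ satisfy (T1)--(T3).
\end{proof}

\section{Proof of Theorem~\ref{thm:tight}}\label{app:tight}

\textbf{Upper bound.} The predictions $\tilde p_q=1$ have distortion at most $P$, and the predictions $\tilde p_q=w_q$ have distortion at most $D$. Run Algorithm 1 with the given predictions or with one of these two, according to which of $\mu,P,D$ is smallest. Theorem~\ref{thm:upper} gives the ratio $O(\min\{\mu,P,D\}+\Lambda)$.

\medskip\noindent
\textbf{Lower bound.} Theorem~\ref{thm:lower} gives $\Omega(\Lambda)$, by taking $c$ to be a small constant multiple of $\Lambda$. For bounded $\Lambda$, the trivial bound of $1$ suffices. It remains to prove a bound of $\Omega(n)$ for $n=\lfloor\min\{\mu,P,D\}\rfloor\ge2$. We use the construction of Motwani, Phillips and Torng~\cite{MPT}.

All weights and predictions are $1$. Release $n$ jobs at time $0$, and let none complete before the first time $\tau$ at which some job has received $n-1$ units of processing. If this never happens, the algorithm has infinite cost when all processing times are $n$. Otherwise, set the processing time of each job to one more than the processing it has received by $\tau$.

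The algorithm now has $n$ jobs, each with remaining time $1$. The total processing time is at most $\tau+n$, and one job has processing time $n$. So an offline schedule can complete all the other jobs by $\tau$.

From $\tau$ on, release a job of processing time $1$ every time unit. During this stream, the algorithm has remaining work at least $n$, and hence at least $n$ pending jobs. The offline schedule has at most $2$. As the stream grows, the resulting lower bound on the ratio tends to $n/2$. All processing times lie in $[1,n]$, so the distortion, the ratio of processing times and the ratio of densities are all at most $n$. \qed

\end{document}
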